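\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\Oo}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{theoremA}{Theorem A}

\begin{document}

\title[The single entropy condition for Burgers' equation]{Energy, weak solutions and the single entropy condition for Burgers' equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L65, 35D30, 35A02}
\keywords{Burgers' equation, entropy conditions, convex integration, staircase laminates, compensated compactness}

\begin{abstract}
The energy inequality for Burgers' equation is meaningful for weak solutions in $L^3_{loc}$. It is known to select the Kruzhkov solution among bounded solutions, and more generally among those in $L^4_{loc}$. We show that it fails to do so without extra integrability. Every bounded initial datum which is not nondecreasing admits infinitely many weak solutions that conserve energy locally and lie, uniformly in time, in weak $L^{2+\sqrt3}_{loc}$. No laminate gives a better exponent. In the positive direction, we lower the exponent $4$ in the selection theorem to $3.9$.
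\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Cauchy problem for the inviscid Burgers equation
\begin{equation}\label{e:B}
\partial_tu+\partial_x\frac{u^2}{2}=0,\qquad u(\cdot,0)=u_0\in L^\infty(\R).
\end{equation}
Unless $u_0$ is nondecreasing, characteristics cross and the solution has to be continued in a weak sense. Weak solutions are not unique, so a selection criterion is needed. The simplest one asks that no energy be created:
\begin{equation}\label{e:E}
\partial_t\frac{u^2}{2}+\partial_x\frac{u^3}{3}\le 0 .
\end{equation}
We ask in which Lebesgue spaces \eqref{e:E} selects a unique solution.

\subsection{Weak solutions}
Both \eqref{e:B} and \eqref{e:E} make sense for $u\in L^3_{loc}(\R\times[0,\infty))$. We call such a function an \emph{admissible solution} with datum $u_0$ if
\begin{subequations}\label{e:weak}
\begin{align}
\iint\Bigl(u\,\partial_t\zeta+\frac{u^2}2\,\partial_x\zeta\Bigr)dx\,dt+\int u_0\,\zeta(\cdot,0)\,dx&=0,\label{e:weak1}\\
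\iint\Bigl(\frac{u^2}2\,\partial_t\zeta+\frac{u^3}3\,\partial_x\zeta\Bigr)dx\,dt+\int \frac{u_0^2}2\,\zeta(\cdot,0)\,dx&\ge0\label{e:weak2}
\end{align}
\end{subequations}
for all nonnegative $\zeta\in C_c^\infty(\R\times[0,\infty))$. We call it \emph{conservative} if equality always holds in \eqref{e:weak2}.

\subsection{The single entropy condition}
A weak solution on an open set is an \emph{entropy solution} if
\begin{equation}\label{e:kruzhkov}
\partial_t|u-k|+\partial_x\Bigl(\operatorname{sgn}(u-k)\frac{u^2-k^2}{2}\Bigr)\le0\qquad\text{for all }k\in\R.
\end{equation}
By Kruzhkov's theorem \cite{Kru70}, exactly one bounded entropy solution attains the datum $u_0$ in $L^1_{loc}$. This solution is admissible.

Whether one strictly convex entropy can replace the family \eqref{e:kruzhkov} is a question going back to Kruzhkov; see \cite{KV19} for its history. Panov \cite{P94} gave a positive answer for bounded solutions and convex fluxes. De Lellis, Otto and Westdickenberg found another proof, which for Burgers' equation also covers some unbounded solutions.

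\begin{theoremA}[\cite{DOW04}]
Let $\Omega\subset\R^2$ be open. If $u\in L^4_{loc}(\Omega)$ satisfies Burgers' equation and \eqref{e:E} in $\mathcal D'(\Omega)$, then $u$ is an entropy solution in $\Omega$.
\end{theoremA}

Krupa and Vasseur \cite{KV19} gave a relative entropy proof for bounded solutions with strong traces. Cao and Chen \cite{CC23} treated general convex fluxes and entropies in $L^p_{loc}$, with $p$ dictated by their growth. These results leave open whether \eqref{e:E} selects the entropy solution whenever it makes sense. To our knowledge, no exponent in the range $3\le p<4$ had been decided.

For one-dimensional \emph{systems}, convex integration has recently produced non-uniqueness \cite{CVY24,Kr26}; see \cite{KS22} for obstructions. For Burgers' equation, Panov's theorem excludes bounded admissible examples.

\subsection{Relaxation}
Following Tartar \cite{T79}, we separate the differential equations from the nonlinearity. A function $u$ satisfies Burgers' equation and conserves energy locally exactly when $A=(m_1,m_2,m_3)=(u,u^2,u^3)$ solves the linear system
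\begin{equation}\label{e:lin}
\partial_tm_1+\partial_x\frac{m_2}2=0,\qquad \partial_t\frac{m_2}2+\partial_x\frac{m_3}3=0 .
\end{equation}
The nonlinearity becomes the constraint that $A$ take values in the twisted cubic
\[
K=\{\gamma(w):w\in\R\},\qquad \gamma(w)=(w,w^2,w^3).
\]
Locally, the solutions of \eqref{e:lin} are the fields
\[
A=\mathcal L\phi:=(\phi_{xx},-2\phi_{xt},3\phi_{tt}).
\]
Accordingly we write $\det A=m_1m_3/3-m_2^2/4$. The wave cone $\Lambda=\{\det A=0\}$ consists of the multiples of $(0,0,1)$ and of the vectors $(1,2\sigma,3\sigma^2)$, where $\sigma\in\R$ is the speed of the wave. Rigidity comes from the identity
\begin{equation}\label{e:det}
\det(\gamma(u)-\gamma(w))=\tfrac1{12}(u-w)^4
\end{equation}
and the fact that $\det$ is a null Lagrangian. This accounts for the exponent $4$ in Theorem A.

Our approach is taken from the work of Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS} on magnetic helicity. They overcome the compensated compactness quantity $B\cdot E$ of the Faraday system, below its integrability threshold, by sending a vanishing amount of mass to infinity along an orbit of an anisotropic scaling. This is an anisotropic version of the staircase laminates of \cite{F03,AFS08}. By estimating each time slice, and letting the ratio of the steps tend to $1$, they obtain weak $L^p$ bounds that are uniform in time.

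We apply these ideas to the scaling $(m_1,m_2,m_3)\mapsto(\lambda m_1,\lambda^2m_2,\lambda^3m_3)$. There are two differences. By \eqref{e:det}, no two points of $K$ are connected by a wave. Also, the exponent is not given by H\"older duality and has to be found from the geometry of $K$.

\subsection{Main results}
We use the following notation.
\begin{itemize}
\item \textbf{The exponent.} $p_*=2+\sqrt3=3.732\ldots$
\item \textbf{Function spaces.} $X^p$ is the space of functions $u$ on $\R\times(0,\infty)$ with $\sup_{y\in\R}\int_0^T\int_y^{y+1}|u|^p\,dx\,dt<\infty$ for every $T$.
\item \textbf{Squares and slices.} Squares in the $(x,t)$-plane are open and parallel to the axes. For $Q\subset\R^2$ we put $Q(t)=\{x:(x,t)\in Q\}$. Lebesgue measure in either dimension is denoted by $|\cdot|$.
\item \textbf{Piecewise constant fields.} A field is piecewise constant if its domain is, up to a null set, a countable disjoint union of open \emph{pieces} on which it is constant. After subdividing, we always take the pieces to be squares.
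\item \textbf{Monotone data.} ``Nondecreasing'' means equal a.e.\ to a nondecreasing function.
\end{itemize}

The first theorem shows that the energy inequality alone is not a selection criterion.

\begin{theorem}\label{t:flex}
Suppose that $u_0\in L^\infty(\R)$ is not nondecreasing. Then there are infinitely many conservative solutions $u$ with datum $u_0$ such that
\begin{equation}\label{e:weakLp}
|\{x\in I:|u(x,t)|>R\}|\le C\Bigl(\frac{\|u_0\|_\infty}{R}\Bigr)^{p_*}
\end{equation}
for a.e.\ $t>0$, all intervals $I$ of length $1$ and all $R>0$. The constant $C$ is absolute.
\end{theorem}

The staircase is built in Section \ref{s:stair}, and the theorem is proved in Section \ref{s:flex}. Proposition \ref{p:opt} shows that no laminate can replace weak $L^{p_*}$ by $L^{p_*}$.

The second theorem shows that the exponent suggested by compensated compactness is not the threshold either.

\begin{theorem}\label{t:rigid}
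Let $\Omega\subset\R^2$ be open and let $u\in L^{39/10}_{loc}(\Omega)$ solve Burgers' equation in $\mathcal D'(\Omega)$. If $\partial_t(u^2/2)+\partial_x(u^3/3)$ is a locally finite signed measure, then $u\in L^4_{loc}(\Omega)$. In particular, Theorem A holds with $4$ replaced by $39/10$.
\end{theorem}

The proof, in Section \ref{s:rigid}, uses a Lipschitz truncation in the time direction only. For the Cauchy problem we obtain the following.

\begin{corollary}\label{c:unique}
Let $u_0\in L^\infty(\R)$.
\begin{enumerate}
\item[(i)] If $3<p<p_*$, the admissible solution in $X^p$ with datum $u_0$ is unique if and only if $u_0$ is nondecreasing.
\item[(ii)] If $p\ge 39/10$, the Kruzhkov solution is the only admissible solution in $X^p$ with datum $u_0$.
\end{enumerate}
\end{corollary}

We do not determine the exact threshold, which lies in $[2+\sqrt3,\,3.9]$.

Compensated compactness for Burgers' equation \cite{T79,S82} also fails below $p_*$ if the energy is the only entropy under control.

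\begin{corollary}\label{c:compact}
Let $u_0\ne0$ be bounded with compact support. There are conservative solutions $u^{(k)}$ with datum $u_0$, bounded in $L^\infty(0,T;L^{p_*,\infty}(\R))$ for every $T$, such that $\|u^{(k)}(\cdot,t)\|_{L^2}=\|u_0\|_{L^2}$ for a.e.\ $t$ and $u^{(k)}$ converges in distributions to a function that does not solve Burgers' equation.
\end{corollary}

Both corollaries are proved in Section \ref{s:cor}.

\section{Weak solutions of the relaxed system}\label{s:stair}

In this section $p=p_*$, and $C$ denotes absolute constants. We say that two fields $A,\tilde A\in L^1(Q;\R^3)$ have the \emph{same boundary values} if
\begin{equation}\label{e:bc}
(\tilde A-A)\mathbf 1_Q\quad\text{solves \eqref{e:lin} in }\mathcal D'(\R^2).
\end{equation}
Condition \eqref{e:bc} is preserved under $L^1$ limits. It is also preserved when countably many modifications on disjoint subsets are glued, provided the result is integrable. If $Q$ is a square, testing \eqref{e:bc} with linear functions and with functions of $t$ gives
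\begin{equation}\label{e:means}
\int_Q(\tilde A-A)=0,\qquad \int_{Q(t)}(\tilde m_1-m_1)\,dx=0\quad\text{for a.e. }t.
\end{equation}

Our aim is to replace a constant by a $K$-valued field with the same boundary values.

\subsection{The basic staircase}
Think of $A=(m_1,m_2,m_3)$ as the first three moments of a random variable. Its variance and third central moment are
\[
V=m_2-m_1^2,\qquad W=m_3-3m_1m_2+2m_1^3 .
\]
The functions $(m_1,V,W)$ are global coordinates on $\R^3$, and $K=\{V=W=0\}$. Put
\[
\U=\{V>0\},\qquad S=\sqrt V\quad\text{on }\U.
\]
The $\Lambda$-lines that enter $\U$ from $\gamma(w)$ are parametrized by
\begin{equation}\label{e:lines}
P(w,s,\alpha)=\gamma(w)+\alpha s\,\bigl(1,\,2(w+s),\,3(w+s)^2\bigr),\qquad s\ne0,\quad 0<\alpha<2 .
\end{equation}
At the point \eqref{e:lines} we have
\begin{equation}\label{e:coords}
m_1=w+\alpha s,\qquad V=s^2v(\alpha),\qquad W=s^3\omega(\alpha),
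\end{equation}
where
\[
v(\alpha)=\alpha(2-\alpha),\qquad \omega(\alpha)=\alpha(3-6\alpha+2\alpha^2).
\]
The skewness $\kappa=\omega/v^{3/2}$ satisfies $\kappa'=-3\alpha v^{-5/2}$. Hence $\kappa$ is a decreasing diffeomorphism of $(0,2)$ onto $\R$. It vanishes at
\[
\alpha_0=\frac{3-\sqrt3}{2}=0.633\ldots
\]
The exponent $p$ enters through the identity
\begin{equation}\label{e:exponent}
p=\frac{2-\alpha_0}{1-\alpha_0},\qquad\text{equivalently}\qquad \psi'(\alpha_0)=0\quad\text{for }\psi(\alpha)=\alpha\,v(\alpha)^{-p/2}.
\end{equation}

Every $A\in\U$ has a \emph{normal form} $A=P(w,s,\alpha)$ with $0<\alpha\le\alpha_0$. Indeed, by \eqref{e:coords} this amounts to
\[
\alpha=\kappa^{-1}(|W|/S^3),\qquad |s|=S/\sqrt{v(\alpha)},\qquad sW\ge0,\qquad w=m_1-\alpha s.
\]
The numbers $\alpha$ and $|s|$ are unique and depend continuously on $A$. We measure the size of the oscillations in $A$ by the continuous function
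\begin{equation}\label{e:Psi}
\Psi(A)=\alpha|s|^p=S^p\,\psi(\alpha).
\end{equation}

One step of the staircase starts from a normal form and performs the splitting
\begin{equation}\label{e:split}
\delta_{P(w,s,\alpha)}\mapsto\Bigl(1-\frac\alpha\beta\Bigr)\delta_{\gamma(w)}+\frac\alpha\beta\,\delta_{P(w,s,\beta)},\qquad \beta=\alpha_0+\eps .
\end{equation}
Since $\beta>\alpha_0$, the sign of $s$ is reversed in the normal form of $P(w,s,\beta)$. Successive steps therefore deposit mass on $K$ alternately on the two sides of the mean, while the variance grows. By part (iii) of the next lemma, the average of $\Psi$ increases by a factor of at most $1+C\eps^2$, if we set $\Psi=0$ on $K$.

\begin{lemma}\label{l:Psi}
Let $A=P(w,s,\alpha)\in\U$ be in normal form. Then:
\begin{enumerate}
\item[(i)] $S\le2\Psi^{1/p}$ and $|W|\le3\Psi^{3/p}$.
\item[(ii)] $|s|\le\max\{2S,\ \frac43|W|/V\}$ and $\Psi\le V|s|^{p-2}$.
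\item[(iii)] If $0<\eps\le\frac1{10}$ and $\beta=\alpha_0+\eps$, then
$\Psi(P(w,s,\beta))\le(1+C\eps^2)\beta|s|^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $(0,\alpha_0]$ we have $\alpha\le v(\alpha)\le2\alpha$ and $0\le\omega(\alpha)\le3\alpha$. Since $\alpha<1$ and $p>3$, this gives (i) and the second bound in (ii).

If $\alpha\ge1/4$, then $v(\alpha)\ge1/4$, so $|s|\le2S$. If $\alpha<1/4$, then $\omega/v\ge3/4$, so $|s|\le\frac43|W|/V$. This proves (ii).

The normal form of $P(w,s,\beta)$ has parameter $\alpha'=\kappa^{-1}(-\kappa(\beta))$, and $|\alpha'-\alpha_0|\le C\eps$. By \eqref{e:coords} and \eqref{e:Psi},
\[
\Psi(P(w,s,\beta))=|s|^pv(\beta)^{p/2}\psi(\alpha')=\beta|s|^p\,\frac{\psi(\alpha')}{\psi(\beta)} .
\]
The last quotient is $1+O(\eps^2)$ by \eqref{e:exponent}.
\end{proof}

\subsection{Basic construction}
The next two lemmas are standard in convex integration for Hessians, compare \cite{K03,AFS08}. We prove them in the form in which they are used.

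\begin{lemma}\label{l:pc}
Let $Q$ be a square and $\Oo\subset\R^3$ a bounded open set. Let $A:Q\to\Oo$ solve \eqref{e:lin} in $Q$ and be continuous at a.e.\ point. Then there is a piecewise constant field $Q\to\Oo$ with the same boundary values as $A$.
\end{lemma}

\begin{proof}
Let $z$ be a point of continuity. Write $A-A(z)=\mathcal L\phi$ with $\phi\in W^{2,\infty}$, $\phi(z)=0$ and $\nabla\phi(z)=0$. On the disc $B_r(z)$ we have $|\nabla^j\phi|=o(r^{2-j})$ for $j=0,1,2$ as $r\to0$.

Let $\chi_r\in C_c^\infty(B_r(z))$ be a standard cutoff, equal to $1$ on $B_{r/2}(z)$. The field $A-\mathcal L(\chi_r\phi)$ equals $A(z)$ on $B_{r/2}(z)$ and is $A(z)+o(1)$ on $B_r(z)$. So for small $r$ it takes values in $\Oo$. It is still continuous a.e.

By Vitali's covering theorem, finitely many such discs with disjoint closures cover half of $Q$. Modifying $A$ in each of them makes it locally constant on a finite union of discs of measure at least $|Q|/8$. Repeat this in the complement of the closures of those discs, and continue. The fields are uniformly bounded, and at a.e.\ point their values are eventually constant. Their limit is the required field.
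\end{proof}

\begin{lemma}\label{l:wave}
Let $A^+-A^-=a(1,2\sigma,3\sigma^2)$, let $A$ lie on the segment $[A^-,A^+]$, and let $\delta>0$. On every square $Q$ there is a piecewise constant field $\tilde A$, with the same boundary values as the constant $A$, such that $\operatorname{dist}(\tilde A,\{A^-,A^+\})<\delta$ a.e.
\end{lemma}

\begin{proof}
Let $\Oo$ be the open $\delta$-neighbourhood of the segment. Consider, on some square, any constant
\[
B=\theta A^++(1-\theta)A^-+e\in\Oo,\qquad 0\le\theta\le1,\quad|e|<\delta .
\]
Choose a periodic $\Theta\in C^{1,1}(\R)$ such that $\Theta''$ equals $a(1-\theta)$ on an interval occupying the fraction $\theta$ of a period, and $-a\theta$ on the rest. Let $0\le\chi\le1$ be smooth, compactly supported in the square, and equal to $1$ on a subsquare of half the area. Then
\[
B+\mathcal L\bigl(N^{-2}\chi\,\Theta(N(x-\sigma t))\bigr)=B+\chi\,\Theta''\cdot(1,2\sigma,3\sigma^2)+O(N^{-1}).
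\]
For large $N$ this field takes values in $\Oo$. It is continuous a.e., and on the subsquare it is piecewise constant with values $A^\pm+e$.

Divide the rest into squares and make the field piecewise constant there by Lemma \ref{l:pc}. Then repeat the construction on each of these new pieces. Each round halves the unfinished area. Starting from $B=A$, the limit is the required field.
\end{proof}

We now realize the splitting \eqref{e:split}, with $\gamma(w)$ moved slightly into $\U$.

\begin{lemma}[One step]\label{l:step}
Let $A\in\U$, $0<\eps\le\frac1{10}$, and let $Q$ be a square. There is a piecewise constant field $\tilde A:Q\to\U$ with the same boundary values as $A$ whose pieces fall into two families, with unions $Q^+$ and $Q^-$, such that:
\begin{itemize}
\item on $Q^+$,
\begin{equation}\label{e:up}
S(\tilde A)\ge(1+\eps/5)\,S(A),\qquad|\tilde m_1-m_1|\le5\bigl(S(\tilde A)-S(A)\bigr);
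\end{equation}
\item on $Q^-$,
\begin{equation}\label{e:down}
|\tilde m_1-m_1|\le S(A);
\end{equation}
\item for a.e.\ $t$,
\begin{equation}\label{e:slice}
\int_{Q^+(t)}\Psi(\tilde A)\,dx+2^p\int_{Q^-(t)}\Psi(\tilde A)\,dx\le(1+C\eps^2)\,\Psi(A)\,|Q(t)|.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Write $A=P(w,s,\alpha)$ in normal form, and put
\[
\beta=\alpha_0+\eps<\tfrac34,\qquad A^+=P(w,s,\beta),\qquad A^-=P(w,s,\eps^2\alpha).
\]
Apply Lemma \ref{l:wave} with a small $\delta$, and let $Q^\pm$ be the union of the pieces on which $|\tilde A-A^\pm|<\delta$.

On $(0,3/4]$ we have $v\le1$ and $(\sqrt v)'\ge1/4$. Hence
\[
S(A^+)-S(A)\ge\tfrac14(\beta-\alpha)|s|=\tfrac14|m_1(A^+)-m_1(A)|\ge\tfrac\eps4S(A).
\]
Also $|m_1(A^-)-m_1(A)|<\alpha|s|\le S(A)$. So \eqref{e:up} and \eqref{e:down} hold if $\delta$ is small.

Put $\tilde\alpha=(\tilde m_1-w)/s$. For small $\delta$, Lemma \ref{l:Psi}(iii) and the continuity of $\Psi$ give
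\begin{align*}
\tilde\alpha&\ge\beta/(1+\eps^2),& \Psi(\tilde A)&\le(1+C\eps^2)\beta|s|^p&&\text{on }Q^+,\\
\tilde\alpha&\ge0,& \Psi(\tilde A)&\le2\eps^2\alpha|s|^p&&\text{on }Q^-.
\end{align*}
By \eqref{e:means}, $\int_{Q(t)}\tilde\alpha\,dx=\alpha|Q(t)|$ for a.e.\ $t$. Therefore
\[
|Q^+(t)|\le(1+\eps^2)\frac\alpha\beta|Q(t)|,
\]
and \eqref{e:slice} follows since $\Psi(A)=\alpha|s|^p$.
\end{proof}

\subsection{The staircase construction}
An upward step increases $S$ at first order in $\eps$, whereas the loss in \eqref{e:slice} is of second order. We therefore choose step sizes that are square summable but not summable.

\begin{proposition}\label{p:stair}
Let $A_0\in\U$ and let $Q$ be a square. There is $u\in L^3(Q)$ such that $\gamma(u)$ has the same boundary values as $A_0$ and, for a.e.\ $t$ and all $R>0$,
\begin{equation}\label{e:stair}
|\{x\in Q(t):|u(x,t)-m_1(A_0)|>R\}|\le C\,\frac{\Psi(A_0)}{R^p}\,|Q(t)|.
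\end{equation}
\end{proposition}

\begin{proof}
Let $\eps_n=1/(n+10)$. We define piecewise constant fields $A_n:Q\to\U$ and integer-valued functions $j_n$, starting from $A_0$ and $j_0=0$. To obtain $A_{n+1}$, apply Lemma \ref{l:step} with $\eps=\eps_n$ on each piece of $A_n$. Set $j_{n+1}=j_n$ on the resulting sets $Q^+$, and $j_{n+1}=j_n+1$ on the sets $Q^-$.

Put $Z_n=2^{pj_n}\Psi(A_n)$. There are only countably many pieces. So by \eqref{e:slice}, for a.e.\ $t$, every $n$ and every piece $Q'$ of $A_n$,
\[
\int_{Q'(t)}Z_{n+1}\,dx\le(1+C\eps_n^2)\int_{Q'(t)}Z_n\,dx .
\]
Thus $Z_n\prod_{k<n}(1+C\eps_k^2)^{-1}$ is a nonnegative supermartingale on $Q(t)$, for the filtration generated by the pieces. Let $Y=\sup_nZ_n^{1/p}$. Since $\sum\eps_n^2<\infty$, the maximal inequality for nonnegative supermartingales gives
\begin{equation}\label{e:doob}
|\{x\in Q(t):Y>R\}|\le C\,\Psi(A_0)R^{-p}\,|Q(t)| .
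\end{equation}
In particular $Y\in L^3(Q)$, because $p>3$. By Lemma \ref{l:Psi}(i),
\begin{equation}\label{e:SW}
S(A_n)\le2\cdot2^{-j_n}Y,\qquad|W(A_n)|\le3\cdot8^{-j_n}Y^3 .
\end{equation}

Fix a point that lies in a piece of every generation and at which $Y<\infty$. If $j_n$ were eventually constant there, then \eqref{e:up} and $\sum\eps_n=\infty$ would give $S(A_n)\to\infty$, contradicting \eqref{e:SW}. Hence $j_n\to\infty$, and so $V(A_n)\to0$ and $W(A_n)\to0$.

For each $j\ge0$, the indices $n$ with $j_n=j$ form a finite interval. Let $b$ be its last element. The estimates \eqref{e:up} telescope along this interval, and the step from $b$ to $b+1$ obeys \eqref{e:down}. Thus
\[
\sum_{n:\,j_n=j}|m_1(A_{n+1})-m_1(A_n)|\le6S(A_b)\le12\cdot2^{-j}Y .
\]
Summing over $j$, we find that $m_1(A_n)$ converges to a limit $u$ and that
\begin{equation}\label{e:m1}
\sup_n|m_1(A_n)-m_1(A_0)|\le24Y .
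\end{equation}
Consequently $A_n\to\gamma(u)$ a.e., and \eqref{e:stair} follows from \eqref{e:doob} and \eqref{e:m1}.

Finally, \eqref{e:SW} and \eqref{e:m1} give $|A_n|\le C(1+|m_1(A_0)|^3+Y^3)$. So each $A_n$ is integrable and, by induction, has the same boundary values as $A_0$. By dominated convergence the same is true of $\gamma(u)$.
\end{proof}

\subsection{Optimality among laminates}
This subsection is not needed for the theorems. It shows that $\Psi$ plays for the twisted cubic the role that Burkholder's function \cite{Bu84} plays for martingale transforms.

\begin{proposition}\label{p:opt}
Let $(A_n)$ be a martingale with values in $\U\cup K$ and with $A_0$ constant. Suppose that, conditionally on the past, $A_{n+1}$ takes at most two values, whose difference lies in $\Lambda$. If $A_n\to\gamma(u)$ in $L^1$ and $\E|u|^{p_*}<\infty$, then $A_0\in K$.
\end{proposition}

\begin{proof}
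Set $\Psi=0$ on $K$. We first show that $\Psi$ is convex on every $\Lambda$-segment in $\U\cup K$.

Consider the region $W>0$ in $\U$; the region $W<0$ is symmetric to it. Here $s>0$ and $\alpha<\alpha_0$. With $a=\alpha s$ and $\sigma=w+s$, the normal form reads $A=\gamma(w)+a(1,2\sigma,3\sigma^2)$, and $\Psi=as^{p-1}$. Move with velocity $\dot A=(1,2\xi,3\xi^2)$, and put $y=(\xi-\sigma)/s$. Differentiating the normal form gives
\[
\dot w=y^2,\qquad\dot a=1-y^2,\qquad\dot\sigma=y(1+y)/\alpha .
\]
It follows that $\dot\Psi=s^{p-1}\bigl[1+(p-1)y+(p-2-(p-1)\alpha)y^2\bigr]$. Differentiating again and inserting $p=2+\sqrt3$,
\[
\ddot\Psi=(\sqrt3-1)\,s^{p-2}y^2\Bigl[\frac{\sqrt3}{\alpha}(1+y)^2+2y(1+y)+(1-\alpha)y^2\Bigr].
\]
The bracket is a quadratic form in $(1+y,y)$. It is nonnegative when $\sqrt3(1-\alpha)\ge\alpha$, that is, when $\alpha\le\alpha_0$.

By \eqref{e:exponent}, the function $\Psi=S^p\psi(\kappa^{-1}(|W|/S^3))$ is $C^1$ across $\{W=0\}$. The lines considered meet this set in at most three points. So $\Psi$ is convex along them in $\U$, and by continuity also in the direction $(0,0,1)$. A $\Lambda$-segment ending on $K$ has the form \eqref{e:lines}, and $\Psi\to0$ at that end. This proves the claim.

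Next, let $A\in\U$ be the vector of moments of a random variable $X$. By Lemma \ref{l:Psi}(ii) and H\"older's inequality,
\[
\Psi(A)\le C\bigl(V^{p/2}+|W|^{p-2}V^{3-p}\bigr)\le C\,\E|X-\E X|^p .
\]
We have $A_n=\E[\gamma(u)\,|\,\mathcal F_n]$, where $\mathcal F_n$ is the natural filtration. Hence
\[
\Psi(A_0)\le\E\Psi(A_n)\le C\,\E\bigl|u-\E[u\,|\,\mathcal F_n]\bigr|^p\to0 .
\]
Since $\Psi>0$ on $\U$, we conclude that $A_0\in K$.
\end{proof}

\section{Proof of Theorem \ref{t:flex}}\label{s:flex}

We first solve the relaxed system with the given datum, and then apply Proposition \ref{p:stair} wherever this solution is not in $K$. Again $p=p_*$. Let $L=\|u_0\|_\infty$, and fix a Borel representative with $|u_0|\le L$.

\subsection{A subsolution}
We let characteristics cross freely, as in Brenier's averaged multivalued solutions \cite{Br84}. For $t>0$ and $|\xi|<L$ put $F(x,t,\xi)=\mathbf 1_{\{\xi<u_0(x-\xi t)\}}$. Define $\bar A=(\bar m_1,\bar m_2,\bar m_3)$ by
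\begin{equation}\label{e:sub}
\bar m_k(x,t)=(-L)^k+\int_{-L}^Lk\,\xi^{k-1}F(x,t,\xi)\,d\xi .
\end{equation}
Since $\partial_tF+\xi\partial_xF=0$, the field $\bar A$ is a weak solution of \eqref{e:lin} with initial value $\gamma(u_0)$. Let
\[
\Oo=\{A\in\U:\ |m_1|<2L,\ \Psi(A)<(4L)^p\}.
\]
This set is open, and it is bounded by Lemma \ref{l:Psi}(i).

\begin{lemma}\label{l:sub}
The field $\bar A$ takes values in $\Oo\cup K$ and is continuous at all but countably many points of $\{t>0\}$. If $u_0$ is not nondecreasing, then $\bar A\in\Oo$ on a set of positive measure.
\end{lemma}

\begin{proof}
Fix $(x,t)$, write $m=\bar m_1\in[-L,L]$, and let $D(\xi)=F-\mathbf 1_{\{\xi<m\}}$. Then $(\xi-m)D\ge0$, and \eqref{e:sub} gives
\[
V(\bar A)=2\int_{-L}^L|\xi-m|\,|D|\,d\xi,\qquad W(\bar A)=3\int_{-L}^L(\xi-m)^2D\,d\xi .
\]
Hence $0\le V\le4L^2$ and $|W|\le3LV$. If $V=0$, then $D=0$ a.e.\ and $\bar A\in K$. If $V>0$, then $|s|\le4L$ by Lemma \ref{l:Psi}(ii), so $\bar A\in\Oo$.

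Substitute $y=x-\xi t$ in \eqref{e:sub}. By dominated convergence, $\bar A$ is continuous at $(x,t)$ unless the set $\{y:y+tu_0(y)=x\}$ has positive measure. The sets belonging to two different points $(x,t)$ share at most one element. So only countably many of them have positive measure.

Suppose that $u_0$ is not nondecreasing. Then there are numbers $a<b$ such that
\[
N=\{(y',y):\ y'<y,\ u_0(y')>b,\ u_0(y)<a\}
\]
has positive measure. For $a<\xi<\xi'<b$, the linear map $(x,t)\mapsto(x-\xi't,x-\xi t)$ is a bijection from $\{t>0\}$ onto $\{y'<y\}$. On the preimage of $N$ we have $F(x,t,\xi)=0$ and $F(x,t,\xi')=1$. By Fubini's theorem, for a set of points $(x,t)$ of positive measure, $F(x,t,\cdot)$ is not a.e.\ equal to a nonincreasing function. At those points $V>0$.
\end{proof}

\subsection{Inserting the staircases}
Let $G$ be the interior of $\{t>0,\ \bar A\in\Oo\}$. By Lemma \ref{l:sub}, $G$ is nonempty and $\bar A\in K$ a.e.\ outside $G$.

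Fix an integer $k\ge1$. Up to a null set, divide $G$ into countably many squares $Q_i$ of side at most $1/k$. On each $Q_i$, use Lemma \ref{l:pc} to replace $\bar A$ by a piecewise constant field with values in $\Oo$. Then apply Proposition \ref{p:stair} on each of its pieces. This defines $u=u^{(k)}$ a.e.\ in $G$. Outside $G$ we set $u=\bar m_1$.

The pieces that meet $I\times\{t\}$, where $|I|=1$, have disjoint slices inside an interval of length $3$. For $R>4L$, summing \eqref{e:stair} over these pieces, with $R/2$ in place of $R$, gives \eqref{e:weakLp}. For $R\le4L$ the estimate is trivial.

Since $p>3$, \eqref{e:stair} also gives
\begin{equation}\label{e:L1}
\int_{Q_i}|\gamma(u)-\bar A|\le C_L|Q_i| ,
\end{equation}
where $C_L$ depends only on $L$. So the sum $\gamma(u)-\bar A=\sum_i(\gamma(u)-\bar A)\mathbf 1_{Q_i}$ converges in $L^1_{loc}(\R^2)$, and it solves \eqref{e:lin} in $\mathcal D'(\R^2)$. Hence $\gamma(u)$ is a weak solution of \eqref{e:lin} with initial value $\gamma(u_0)$. In other words, $u$ is a conservative solution with datum $u_0$.

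By \eqref{e:means}, $\gamma(u^{(k)})-\bar A$ has mean zero on every $Q_i$. Together with \eqref{e:L1}, this implies
\begin{equation}\label{e:weakconv}
\gamma(u^{(k)})\to\bar A\quad\text{in distributions as }k\to\infty .
\end{equation}
If there were only finitely many different functions $u^{(k)}$, one of them would satisfy $\gamma(u^{(k)})=\bar A$ a.e. This is impossible, since $\bar A\notin K$ on $G$. \qed

\section{Proof of Theorem \ref{t:rigid}}\label{s:rigid}

In this section $p=39/10$. The statement is local. So we may assume that $\Omega$ is a square, that $u\in L^p(\Omega)$, and that
\[
\mu=\partial_t\frac{u^2}{2}+\partial_x\frac{u^3}{3}
\]
is a finite measure on $\Omega$. Constants may now depend on $u$ and on cutoff functions, but not on the truncation level $\ell\ge1$.

There is a potential $h\in W^{1,p/2}(\Omega)$ with $h_x=u$ and $h_t=-u^2/2$. Formally, testing $\mu$ with $h$ produces the integral of $u^4/12$. We test instead with Lipschitz truncations of $h$ and integrate over the level, as Lewis \cite{L93} did for very weak solutions of elliptic systems. Here F.~Riesz's rising sun construction in the time variable alone yields Lipschitz functions, with explicit constants.

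\subsection{The truncation}
For every $\xi\in\R$ we have
\begin{equation}\label{e:subsol}
h_t+\xi h_x=\xi u-u^2/2\le\xi^2/2 .
\end{equation}
Mollifying and integrating along segments, we obtain
\[
h(x',t')\le h(x,t)+\frac{(x'-x)^2}{2(t'-t)}
\]
for all Lebesgue points with $t<t'$. Fixing one of the two points near the bottom or the top of $\Omega$ shows that $h$ is locally bounded.

Let $\chi,\chi_1\in C_c^\infty(\Omega;[0,1])$, with $\chi_1=1$ near the support of $\chi$. Put $g=\chi_1h$, extended by zero to $\R^2$, and choose a representative that is absolutely continuous in $t$ for a.e.\ $x$. Then $g$ is bounded, and \eqref{e:subsol} gives
\begin{equation}\label{e:gsub}
g_t+\xi g_x\le\xi^2/2+C(1+|\xi|)\qquad\text{for all }\xi\in\R .
\end{equation}
Define $g_\ell$ and $u^*\ge0$ by
\[
g_\ell(x,t)=\sup_{\tau\ge0}\Bigl[g(x,t-\tau)-\frac{\ell^2\tau}2\Bigr],\qquad
u^*(x,t)^2=\sup_{\tau>0}\frac{2\bigl(g(x,t-\tau)-g(x,t)\bigr)}{\tau}.
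\]
Then $g\le g_\ell\le\|g\|_\infty$ and $\{g_\ell>g\}=\{u^*>\ell\}$. Since $g_t\in L^{p/2}(\R^2)$, the Hardy--Littlewood maximal theorem in $t$ gives $u^*\in L^p(\R^2)$.

\begin{lemma}\label{l:trunc}
The function $g_\ell$ agrees a.e.\ with a Lipschitz function. Almost everywhere,
\begin{align*}
&\nabla g_\ell=\nabla g&&\text{on }\{u^*\le\ell\},\\
&\partial_tg_\ell=-\ell^2/2,\quad|\partial_xg_\ell|\le\ell+C&&\text{on }\{u^*>\ell\}.
\end{align*}
\end{lemma}

\begin{proof}
The supremum defining $g_\ell$ may be taken over rational $\tau$. Inequality \eqref{e:gsub} is preserved by translations, by adding constants, by finite maxima and by distributional limits. So it holds for $g_\ell$ in distributions.

For a.e.\ $x$, the function $t\mapsto g_\ell+\ell^2t/2$ is the running maximum of $t\mapsto g+\ell^2t/2$. It is therefore nondecreasing, and it is locally constant where $g_\ell>g$. In particular $\partial_tg_\ell\ge-\ell^2/2$.

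Taking $\xi=0$ and $\xi=\pm\ell$ in \eqref{e:gsub} now gives $\partial_tg_\ell\le C$ and $|\partial_xg_\ell|\le\ell+C$. Finally, the gradients of two Sobolev functions agree a.e.\ on the set where the functions coincide.
\end{proof}

\subsection{Two estimates at each level}
Write $d\nu=\chi\,dx\,dt$, and test $\mu$ with the Lipschitz function $\chi g_\ell$. Since $g_\ell$ is bounded uniformly in $\ell$ and $u\in L^3(\Omega)$,
\[
\int\Bigl(\frac{u^2}2\,\partial_tg_\ell+\frac{u^3}3\,\partial_xg_\ell\Bigr)d\nu\le C .
\]
By Lemma \ref{l:trunc}, the integrand equals $u^4/12$ on $\{u^*\le\ell\}$. Elsewhere it is at least $-\ell^2u^2/4-(\ell+C)|u|^3/3$. Therefore
\begin{equation}\label{e:I}
\int_{\{u^*\le\ell\}}u^4\,d\nu\le C+\int_{\{u^*>\ell\}}\bigl(4\ell|u|^3+3\ell^2u^2\bigr)\,d\nu .
\end{equation}

On the support of $\chi$ we also have $\partial_t(g_\ell-g)=\frac12(u^2-\ell^2)\mathbf 1_{\{u^*>\ell\}}$. Integrating by parts,
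\begin{equation}\label{e:II}
\Bigl|\int_{\{u^*>\ell\}}(u^2-\ell^2)\,d\nu\Bigr|=2\Bigl|\iint\chi_t\,(g_\ell-g)\Bigr|\le C|\{u^*>\ell\}|\le C\ell^{-2}.
\end{equation}
Combining \eqref{e:I} with $\frac{13}2\ell^2$ times \eqref{e:II} gives
\begin{equation}\label{e:III}
\int_{\{u^*\le\ell\}}u^4\,d\nu\le C+\int_{\{u^*>\ell\}}\Pi(\ell,|u|)\,d\nu,
\end{equation}
where
\[
\Pi(\ell,y)=4\ell y^3+\tfrac{19}2\ell^2y^2-\tfrac{13}2\ell^4 .
\]

\subsection{Integrating over the levels}

\begin{lemma}\label{l:poly}
For $y\ge0$ and $0<\ell_0<\ell_1$,
\[
\int_{\ell_0}^{\ell_1}\ell^{p-5}\,\Pi(\ell,y)\,d\ell\le10\,y^4\ell_1^{\,p-4}.
\]
\end{lemma}

\begin{proof}
The quotient $\Pi(\ell,y)/\ell^4$ is nonincreasing in $\ell$. So the integrand changes sign at most once, from positive to negative. The integral is therefore at most the larger of $0$ and
\[
\int_0^{\ell_1}\ell^{p-5}\,\Pi(\ell,y)\,d\ell=\ell_1^{\,p}\Bigl(\frac{40}9r^3+5r^2-\frac53\Bigr),\qquad r=\frac y{\ell_1}.
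\]
Using $r^3\le\frac34r^4+\frac13r^2$, and then $\frac{175}{27}<\frac{20}3$ and $r^2\le r^4+\frac14$, we get
\[
\frac{40}9r^3+5r^2-\frac53\le\frac{10}3r^4+\frac{175}{27}r^2-\frac53\le10r^4 .\qedhere
\]
\end{proof}

Multiply \eqref{e:III} by $\ell^{p-5}$ and integrate over $(\ell_0,\infty)$, where $\ell_0\ge1$. The integrals on the right converge absolutely, because $u,u^*\in L^p$. Since $4-p=1/10$, Fubini's theorem gives
\[
10\int u^4\max\{u^*,\ell_0\}^{p-4}\,d\nu\le C\ell_0^{\,p-4}+\int_{\{u^*>\ell_0\}}\int_{\ell_0}^{u^*}\ell^{p-5}\,\Pi(\ell,|u|)\,d\ell\,d\nu<\infty .
\]
By Lemma \ref{l:poly}, the double integral is at most the contribution of $\{u^*>\ell_0\}$ to the left side. Subtracting that contribution and dividing by $\ell_0^{\,p-4}$, we obtain
\[
\int_{\{u^*\le\ell_0\}}u^4\,d\nu\le C .
\]
Letting $\ell_0\to\infty$ gives $\iint\chi u^4<\infty$. Thus $u\in L^4_{loc}(\Omega)$.

A nonpositive distribution is a locally finite measure, so the last assertion of the theorem follows from Theorem A. \qed

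\section{Proof of Corollaries \ref{c:unique} and \ref{c:compact}}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{c:unique}]
Let $L=\|u_0\|_\infty$. By \eqref{e:weakLp}, the solutions of Theorem \ref{t:flex} lie in $X^p$ for every $p<p_*$. This gives the non-uniqueness in (i).

Both uniqueness statements use the following observation. Let $u\in X^p$ with $p>3$. Suppose that $e\ge0$ and $q$ are locally integrable, that $\partial_te+\partial_xq\le0$ holds weakly with initial value $0$, and that
\begin{equation}\label{e:flux}
|q|\le Me+2M^{3-p}|u|^p\qquad\text{for all }M\ge L+1 .
\end{equation}
Then $e=0$. To see this, let $\rho$ be a smooth nonincreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Testing with $\rho((|x|+Mt)/R)$, $R\ge1$, gives for a.e.\ $T$
\[
\int e(x,T)\,\rho\Bigl(\frac{|x|+MT}{R}\Bigr)dx\le\frac{CM^{3-p}}{R}\int_0^T\!\!\int_{-2R}^{2R}|u|^p\,dx\,dt\le C_TM^{3-p}.
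\]
Let $R\to\infty$ and then $M\to\infty$.

Now let $u_0$ be nondecreasing, let $u\in X^p$ be admissible, and let $\bar u$ be the Kruzhkov solution. We use the relative entropy method \cite{D79}, with
\[
e=\tfrac12(u-\bar u)^2,\qquad q=\tfrac16(u-\bar u)^2(2u+\bar u).
\]
First replace $\bar u$ by the solution whose datum is a mollification of $u_0$. This solution is smooth and nondecreasing in $x$. Combining \eqref{e:weak2} with \eqref{e:weak1} tested against $\zeta\bar u$ gives
\[
\partial_te+\partial_xq\le-e\,\partial_x\bar u\le0,
\]
with initial value $\frac12(u_0-\bar u(\cdot,0))^2$. As the mollification is removed, these solutions converge boundedly and in $L^1_{loc}$ to the Kruzhkov solution. In the limit we obtain $\partial_te+\partial_xq\le0$ with initial value $0$. Distinguishing $|u|\le M$ from $|u|>M$ gives \eqref{e:flux}. Hence $u=\bar u$, which proves (i).

For (ii), let $u\in X^p$ be admissible with $p\ge39/10$. By Theorem \ref{t:rigid}, it satisfies \eqref{e:kruzhkov} for $t>0$. By \eqref{e:weak}, as $t\to0$ outside a null set, $u(\cdot,t)\to u_0$ in distributions and
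\[
\limsup_{t\to0}\int\zeta\,u(\cdot,t)^2\,dx\le\int\zeta\,u_0^2\,dx\qquad\text{for }0\le\zeta\in C_c^\infty(\R).
\]
So the datum is attained strongly in $L^2_{loc}$. The observation therefore applies to
\[
e=(|u|-L)_+,\qquad q=\tfrac12\operatorname{sgn}(u)\,(u^2-L^2)_+ ,
\]
and yields $|u|\le L$. Kruzhkov's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:compact}]
Let $u_0$ be supported in $[-r,r]$. Since $u_0\neq0$, it is not nondecreasing. Take the solutions $u^{(k)}$ of Section \ref{s:flex}. For $|x|>r+Lt$ we have $\bar A=0$, and hence $u^{(k)}=0$. The uniform bound now follows from \eqref{e:weakLp}. Conservation of the $L^2$ norm follows from equality in \eqref{e:weak2}.

By \eqref{e:weakconv}, $u^{(k)}\to\bar m_1$ in distributions, and by \eqref{e:lin}
\[
\partial_t\bar m_1+\partial_x\frac{\bar m_1^2}{2}=-\frac12\,\partial_xV(\bar A).
\]
The function $V(\bar A)$ has compact support in $x$ at each time, and it is positive on the open set $G\ne\emptyset$. So the right side is not zero.
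\end{proof}

\end{document}
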